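\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\PGL}{\mathsf{PGL}}
\newcommand{\Hol}{\mathsf{Hol}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{extTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{question}[lemma]{Question}

\title[Super-Strong Approximation for Vieta Involutions]{Super-Strong Approximation for Vieta Involutions over $p$-adic Integers, by Means of Flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An equation of degree two in each of $n$ variables carries $n$ Vieta involutions, and its solutions modulo $p^k$ form a graph. We give a criterion, checked modulo $p^2$, for the involutions to have a spectral gap on the $p$-adic solutions, so that these graphs are expanders as $k\to\infty$. For $n\geq 86$ the criterion holds, with connected graphs, for all but a proportion $O(p^{-1/7})$ of the equations. For $n=3$ and every $p\geq7$ it holds on a component of some K3 surfaces over $\Q$. The gap comes from lines modulo $p$ along which an involution is not an isometry. Markoff surfaces have no such lines, and their expansion is left open.
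\end{abstract}
\maketitle

\section{Introduction}

A \emph{Wehler form} in $n\geq3$ variables is a polynomial $F(x_1,\ldots,x_n)$ of degree at most two in each variable, viewed as a section of $\mathcal{O}(2,\ldots,2)$ on $(\PP^1)^n$. Let $X$ be its zero scheme. A general $X$ is a K3 surface if $n=3$ and a Calabi--Yau variety if $n>3$ \cite{CO15}. Writing $F=Ax_i^2+Bx_i+C$, we get the Vieta involution
\[\sigma_i\colon x_i\mapsto -B/A-x_i,\]
and we put $\Gamma=\langle\sigma_1,\ldots,\sigma_n\rangle$. For $F$ over $\Z_p$, the \emph{Vieta graph} $\G_k$ has vertex set $X(\Z/p^k\Z)$, two points being adjacent when they differ in exactly one coordinate (compare \cite{Nic26}).

The best studied case is the affine Markoff surface $X_D\colon x^2+y^2+z^2=xyz+D$. For $D=0$ the nonzero points modulo $p$ form a connected graph for large $p$ \cite{BGS16,Che24}, and a recent preprint treats every $p\geq5$ \cite{Con26}. Our starting point is the passage from $p$ to $p^k$. It extends a result announced by Bourgain, Gamburd and Sarnak; here $X_D^\ast$ is the smooth locus.

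\begin{extTheorem}[Jang \cite{Jan25}]
Let $p>3$, and let $D\equiv0\pmod{p^2}$ or $\left(\frac{D-4}{p}\right)=1$. Then transitivity of $\mathsf{Aut}(X_D^\ast)$ on $X_D^\ast(\F_p)$ implies that all of its orbits in $X_D^\ast(\Z_p)$ are dense.
\end{extTheorem}

Cantat and Jang \cite{CJ24} describe orbit closures on more general affine surfaces. These results are qualitative. The quantitative property, \emph{super-strong approximation}, says that the graphs are expanders; see \cite{Gam23} for the conjecture on Markoff graphs. Modulo $p^k$ it is known for Zariski dense subgroups of semisimple groups \cite{BG08,SG17}, and nonlinear expanders have been built from groups with property (T) \cite{CK23}. We know of no earlier result of this kind for Vieta involutions, apart from quotients of linear actions. We prove that it holds for almost every equation in many variables.

Let $\Omega$ be a component of $\G_1$ consisting of smooth points. Let $M(\Omega)\subset X(\Z_p)$ and $\G_k(\Omega)\subset\G_k$ be the parts lying above $\Omega$. The set $M(\Omega)$ has a measure $\mu$ giving mass $p^{-(n-1)k}$ to each class modulo $p^k$. We say that $\Gamma$ has a \emph{spectral gap} on $M(\Omega)$ if it preserves $\mu$ and there is $\varepsilon>0$ with
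\begin{equation}\label{eqn:gap}
\sum_{i=1}^n\|f\circ\sigma_i-f\|^2\geq\varepsilon\|f\|^2\qquad\text{for all }f\in L^2(M(\Omega))\text{ of mean zero.}
\end{equation}
Then the $\G_k(\Omega)$ are \emph{expanders}: a set $S$ of at most half of the vertices has at least $\varepsilon'|S|$ neighbors outside $S$, with $\varepsilon'>0$ independent of $k$ (Proposition \ref{lem:graphs}).

\begin{theorem}\label{thm:main}
Fix $n\geq86$. All but a proportion $O_n(p^{-1/7})$ of the Wehler forms over $\F_p$ have the following property. For every lift $F$ to $\Z_p$, the group $\Gamma$ has a spectral gap on $X(\Z_p)$, and the graphs $\G_k$, $k\geq1$, are connected and form a family of expanders.
\end{theorem}

\begin{theorem}\label{thm:k3}
For every prime $p\geq7$ there is a congruence class modulo $p^2$ of Wehler forms in three variables, and a component $\Omega$ of their common graph $\G_1$, such that $\Gamma$ has a spectral gap on $M(\Omega)$. This class contains smooth K3 surfaces over $\Q$, and the $\G_k(\Omega)$ have spanning subgraphs that are expanders of bounded degree.
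\end{theorem}

Both theorems follow from one criterion. A \emph{line} is a fiber, over $\F_p$, of a projection $(\PP^1)^n\to(\PP^1)^{n-1}$ forgetting one coordinate. It is \emph{degenerate} if $F$ vanishes on it modulo $p$. If the line through $P\in X(\F_p)$ in direction $i$ is not degenerate, then $\sigma_i$ is a local isomorphism over $\Z_p$ at $P$, and we call $P\mapsto\sigma_iP$ a \emph{regular move}. Let $T_P$ be the tangent space of $X$ modulo $p$ at $P$. The \emph{holonomy group} $\Hol_P\subset\mathsf{GL}(T_P)$ consists of the differentials of all sequences of regular moves from $P$ to $P$.

Let $L$ be a degenerate line. Take a coordinate $x$ along $L$, and coordinates $y=(y_1,\ldots,y_{n-1})$ on the other factors vanishing on $L$. Then $F=A(y)x^2+B(y)x+C(y)$, with $A,B,C$ in $\mm=(p,y_1,\ldots,y_{n-1})$. Let $e_P\in T_P$ be a nonzero vector tangent to $L$. We say that $L$ is
\begin{itemize}
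\item \emph{flopping} if $A,B,C$ are linearly independent in $\mm/\mm^2$;
\item \emph{spread} if, for each $P\in L(\F_p)$, fewer than half of the covectors in each $\Hol_P$-orbit of $T_P^\ast\setminus\{0\}$ vanish on $e_P$.
\end{itemize}
For $n=3$, being spread means that the $\Hol_P$-orbit of the direction of $e_P$ always has at least three elements.

\begin{theorem}\label{thm:criterion}
Let $n\geq3$, let $p$ be any prime, and let $\Omega$ be a component of $\G_1$ consisting of smooth points. Suppose that $\Omega$ contains a degenerate line, and that all of its degenerate lines are flopping and spread. Then $\Gamma$ has a spectral gap on $M(\Omega)$.
\end{theorem}

\subsection{Proof Sketch}
The oscillation of a function at any scale $p^{-k}$, $k\geq2$, has a direction, which is a covector modulo $p$. So a function determines a distribution of mass on a finite set of covectors, whatever its scale.
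\begin{enumerate}
\item Regular moves permute this mass. For an almost invariant function it is therefore almost constant on holonomy orbits.
\item Above a flopping line, the involution turns all oscillation along the line into oscillation across it (Proposition \ref{lem:flop}). So about half of the mass there, or more, sits on covectors vanishing on the line.
\end{enumerate}
On a spread line these two facts force the mass to vanish. For Theorem \ref{thm:main} we show, by first and second moments, that the regular moves of a random form are transitive and have irreducible holonomy.

Obtaining a gap from the absence of an invariant measure on directions goes back to the work of Margulis and Burger on $\mathsf{SL}_2(\Z)\ltimes\Z^2$ \cite{Bur91}. The closest earlier results are those of DeWitt, Dolgopyat and Zhang for diffeomorphisms of real manifolds \cite{DD25,DDZ26}. Moving along orbits of $\sigma_i\sigma_j$ in fibers is the method of \cite{BGS16}, taken up for K3 surfaces in \cite{FLST22}. The use of powers of $\sigma_i\sigma_j$ as transvections is borrowed from \cite{Jan25}. For flops of K3 surfaces over $p$-adic rings, see \cite{LM18}.

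\subsection{Outline of the Paper}
Section \ref{sec:levels} decomposes functions by direction. Section \ref{sec:flop} studies a flopping line and proves Theorem \ref{thm:criterion}. Section \ref{sec:random} proves residual transitivity for random forms. Section \ref{sec:holonomy} computes holonomy groups and proves Theorems \ref{thm:main} and \ref{thm:k3}. Section \ref{sec:general} explains what the method does not reach.

\subsection{Standing Notations}
We fix a nontrivial additive character $\chi$ of $\F_p$, and $|\cdot|$ denotes both cardinality and the $p$-adic absolute value. For a smooth point $P\in X(\F_p)$, the \emph{level 1 polydisk} $D_P\cong\Z_p^{n-1}$ is the set of points of $X(\Z_p)$ reducing to $P$. In statements about random forms, $c=1/7$, the prime $p$ is large, and implied constants depend only on $n$.

\section{Functions on Level 1 Polydisks}\label{sec:levels}

\subsection{Directions of Oscillation}
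Let $P$ be smooth and $k\geq2$. The space $T_P$ acts on the classes modulo $p^k$ in $D_P$ by $z\mapsto z+p^{k-1}u$, and its orbits are the classes modulo $p^{k-1}$. For $\xi\in T_P^\ast\setminus\{0\}$, let $\HH_k(P,\xi)$ be the space of functions on $D_P$ that depend on $z$ modulo $p^k$ and satisfy
\[f(z+p^{k-1}u)=\chi(\xi(u))f(z)\qquad(u\in T_P).\]
Put $\HH(P,\xi)=\bigoplus_{k\geq2}\HH_k(P,\xi)$, and let $\HH_0$ be the finite dimensional space of functions constant on every $D_P$. Fourier analysis on $T_P$ at each level gives an orthogonal sum
\begin{equation}\label{eqn:decomposition}
L^2(M(\Omega))=\HH_0\oplus\bigoplus_{P\in\Omega}\ \bigoplus_{\xi\neq0}\HH(P,\xi).
\end{equation}
Write $a_f(P,\xi)$ for the norm of the component of $f$ in $\HH(P,\xi)$.

\begin{lemma}\label{lem:regular}
If $P\mapsto P'=\sigma_iP$ is a regular move and $\xi'\in T_{P'}^\ast\setminus\{0\}$, then
\[|a_f(P,\xi'\circ d\sigma_i)-a_f(P',\xi')|\leq\|f\circ\sigma_i-f\|.\]
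\end{lemma}
\begin{proof}
The map $\sigma_i\colon D_P\to D_{P'}$ is a bijection on classes modulo $p^k$, and $\sigma_i(z+p^{k-1}u)\equiv\sigma_i(z)+p^{k-1}d\sigma_i(u)\pmod{p^k}$. So it preserves $\mu$, and composition with it maps $\HH(P',\xi')$ isometrically onto $\HH(P,\xi'\circ d\sigma_i)$.
\end{proof}

\subsection{From the Gap to the Graphs}
Let $\G_k'(\Omega)$ be the spanning subgraph of $\G_k(\Omega)$ whose edges join the classes of $z$ and $\sigma_iz$, for $z\in M(\Omega)$.

\begin{proposition}\label{lem:graphs}
Assume \eqref{eqn:gap}.
\begin{enumerate}[(a)]
\item The graphs $\G_k'(\Omega)$, hence the $\G_k(\Omega)$, are expanders with $\varepsilon'=\varepsilon/4n$.
\item Consider the Markov chain on $\G_k(\Omega)$ that picks a random coordinate and resamples it uniformly among the solutions. Its spectral gap is at least $\varepsilon/4n$, so it mixes in $O(k)$ steps.
\end{enumerate}
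\end{proposition}
\begin{proof}
(a) Identify $S$ with its preimage in $M(\Omega)$, and apply \eqref{eqn:gap} to the indicator of $S$ minus its mean. This gives $2\sum_i\mu(\sigma_iS\setminus S)\geq\varepsilon\mu(S)/2$. Each set $\sigma_iS\setminus S$ lies above neighbors of $S$.

(b) Resampling the $i$-th coordinate is an orthogonal projection $E_i$ whose image consists of $\sigma_i$-invariant functions. Hence $\|f\circ\sigma_i-f\|^2\leq4\langle f-E_if,f\rangle$. Now sum over $i$.
\end{proof}

\section{Local Analysis of a Flopping Line}\label{sec:flop}

Let $L$ be a flopping line whose $\F_p$-points are smooth, and let $\sigma$ be the involution in its direction. The \emph{tube} of $L$ is the union $U$ of the $D_P$ with $P\in L(\F_p)$. By the \emph{linear part} of a polynomial we mean its differential in $y$ at $y=0$, reduced modulo $p$.

Let $Z$ be the set of common zeros of $A,B,C$ in $(p\Z_p)^{n-1}$. If their linear parts are independent, then $Z$ is a manifold of dimension $n-4$. Otherwise the linear parts have rank two and some combination of $A,B,C$ is $p$ modulo $\mm^2$, so $Z$ is empty. In both cases $\sigma\colon U\to U$ is defined and analytic outside the null set $\PP^1(\Z_p)\times Z$.

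\subsection{Parametrizing the Tube by the Two Roots}
For $P,P'\in L(\F_p)$, possibly equal, put
\[D(P,P')=\{z\in D_P:\sigma z\in D_{P'}\}.\]
As $|\PP^1(\F_p)|\geq3$, we can choose the coordinate $x$ so that $P$ and $P'$ have finite coordinates, with lifts $x_0,x_0'\in\Z_p$. Put
\[G_1=B+(x+x')A,\qquad G_2=C-xx'A.\]
The equations $G_1=G_2=0$ say that $At^2+Bt+C=A(t-x)(t-x')$. Let $Y$ be their solution set in $(x_0+p\Z_p)\times(x_0'+p\Z_p)\times(p\Z_p)^{n-1}$. Then $(x,x',y)\mapsto(x,y)$ is a bijection from $Y\setminus\{A=0\}$ onto $D(P,P')$, and $\sigma$ exchanges $x$ and $x'$. We call $P$ and $P'$ \emph{linked} if the linear parts of $G_1$ and $G_2$ at $(x_0,x_0')$ are independent.

\begin{lemma}\label{lem:roots}
\begin{enumerate}[(a)]
\item If $P,P'$ are not linked, then $D(P,P')$ is empty.
\item If they are linked, then after renumbering the $y_j$, the set $Y$ is parametrized by $(x,x',y_3,\ldots,y_{n-1})\in(x_0,x_0',0,\ldots,0)+(p\Z_p)^{n-1}$, and
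\begin{equation}\label{eqn:density}
d\mu=|A|\,dx\,dx'\,dy_3\cdots dy_{n-1}.
\end{equation}
In particular $\mu(D(P,P'))>0$, and $\sigma$ preserves $\mu$.
\item Each $P$ is linked to all points of $L(\F_p)$ with at most one exception.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Fix $x,x'$. Some combination $\alpha G_1+\beta G_2$ with $(\alpha,\beta)\not\equiv0\pmod p$ has zero linear part. It is nonzero in $\mm/\mm^2$ because $L$ is flopping. So it is a unit times $p$ modulo $\mm^2$, and it has no zero in $(p\Z_p)^{n-1}$.

(b) We may assume that $J=\partial(G_1,G_2)/\partial(y_1,y_2)$ is a unit. By Hensel's lemma, when the other variables are fixed,
\begin{equation}\label{eqn:hensel}
(y_1,y_2)\mapsto(G_1,G_2)\ \text{ is an isometry of $(p\Z_p)^2$ onto itself.}
\end{equation}
This gives the parametrization. The measure $\mu$ is the absolute value of the residue form $\omega=(dx\wedge dy)/dF$, where $dy=dy_1\wedge\cdots\wedge dy_{n-1}$. Since $F=xG_1+G_2$ does not involve $x'$, and $\partial G_1/\partial x'=A$, we have on $Y$, up to signs,
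\[\frac{\omega}{A}=\frac{dx\wedge dx'\wedge dy}{dF\wedge dG_1}=\frac{dx\wedge dx'\wedge dy}{dG_2\wedge dG_1}=\frac{dx\wedge dx'\wedge dy_3\wedge\cdots\wedge dy_{n-1}}{J}.\]
This is \eqref{eqn:density}, which is symmetric in $x$ and $x'$. The subset $\{A=0\}$ of $Y$ lies above $Z$, so it has dimension at most $n-2$. Hence the total mass is positive.

(c) If the linear parts of $A,B,C$ are independent, all pairs are linked. Otherwise they satisfy a single relation, which is a linear form $\kappa$ on binary quadratic forms over $\F_p$. As linear forms in the coefficients $A,B,C$, the elements $G_1,G_2$ span the annihilator of $(t-x_0)(t-x_0')$. So $P,P'$ fail to be linked exactly when $\kappa$ vanishes on this product. For fixed $P$ this is a linear condition on $P'\in\PP^1$. If it held identically, $\kappa$ would be a multiple of evaluation at $x_0$. Then $F(x_0,y)$ would have zero linear part, and $P$ would be singular.
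\end{proof}

\subsection{The Flop Changes Directions}
Let $\HH^+$ be the sum of the $\HH(P,\xi)$ with $P\in L(\F_p)$ and $\xi(e_P)\neq0$. Let $\HH^-$ be the sum of those with $\xi(e_P)=0$. Write $\Pi^\pm$ for the orthogonal projections onto them.

\begin{proposition}\label{lem:flop}
Composition with $\sigma$ maps $\HH^+$ into $\HH^-$. Consequently, for all $f\in L^2(U)$,
\begin{equation}\label{eqn:flop}
\|\Pi^+f\|\leq\|\Pi^-f\|+\|f\circ\sigma-f\|.
\end{equation}
\end{proposition}
\begin{proof}
Let $f\in\HH_k(P,\xi)$ with $\xi(e_P)\neq0$, and let $g$ be any function on $U$ that depends only on $z$ modulo $p^k$. We claim that $\langle f,g\circ\sigma\rangle=0$.

Fix $P'$ linked to $P$, and normalize $e_P=\partial_x$. Let $\varphi\colon Y\to Y$ be the bijection $x\mapsto x+p^{k-1}$ in the parameters of Lemma \ref{lem:roots}(b). It sends $(x,x',y)$ to a point $(x+p^{k-1},x',\tilde y)$. At $(x+p^{k-1},x',y)$ the functions $G_1,G_2$ take the values $p^{k-1}A(y)$ and $-p^{k-1}x'A(y)$. So \eqref{eqn:hensel} gives
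\[|\tilde y-y|\leq p^{-(k-1)}|A(y)|\leq p^{-k}.\]
The first inequality shows that $|A(\tilde y)|=|A(y)|$, so $\varphi$ preserves $\mu$ on $D(P,P')$. The second shows that
\[\varphi(z)\equiv z+p^{k-1}e_P,\qquad\sigma\varphi(z)\equiv\sigma(z)\pmod{p^k}.\]
Thus the substitution $\varphi$ multiplies the integral of $f\cdot\overline{g\circ\sigma}$ over $D(P,P')$ by $\chi(\xi(e_P))$. Replacing $\chi$ by a fixed character changes nothing here, and $\chi(\xi(e_P))\neq1$. So the integral vanishes. Summing over $P'$ proves the claim.

The operator $\sigma^\ast f=f\circ\sigma$ is a self-adjoint unitary involution. By the claim, $\sigma^\ast\HH^+$ is orthogonal to $\HH_0$. It is also orthogonal to $\HH^+$: for two functions of levels $j\leq k$, apply the claim with $f$ the one of level $k$. By \eqref{eqn:decomposition}, $\sigma^\ast\HH^+\subset\HH^-$. Therefore $\|\Pi^+\sigma^\ast f\|\leq\|\Pi^-f\|$, and \eqref{eqn:flop} follows from the triangle inequality.
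\end{proof}

\subsection{Proof of Theorem \ref{thm:criterion}}
By Lemma \ref{lem:roots}, each $\sigma_i$ is defined almost everywhere on $M(\Omega)$ and preserves $\mu$. Suppose that \eqref{eqn:gap} fails. Then there are unit vectors $f_j$ of mean zero with $\|f_j\circ\sigma_i-f_j\|\to0$ for all $i$. There are finitely many pairs $(P,\xi)$. So we may assume that $a_{f_j}$ converges to a function $a$, and that the component of $f_j$ in $\HH_0$ converges to a function $f$.

By Lemma \ref{lem:regular}, $a$ is invariant under regular moves. In particular $a(P,\cdot)$ is constant on $\Hol_P$-orbits. For a degenerate line $L\subset\Omega$, \eqref{eqn:flop} gives
\[\sum_{P\in L(\F_p)}\Bigl(\sum_{\xi(e_P)\neq0}a(P,\xi)^2-\sum_{\xi(e_P)=0}a(P,\xi)^2\Bigr)\leq0.\]
Since $L$ is spread, each orbit on which $a\neq0$ contributes a positive amount. Hence $a$ vanishes above all degenerate lines. Any point of $\Omega$ has a path in $\G_1$ to a degenerate line, and the moves made before first meeting such a line are regular. So $a=0$ everywhere.

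Thus $f_j\to f$ in norm, and $f\in\HH_0$ is an invariant unit vector of mean zero. As a function on $\Omega$, it is constant along regular moves, and on linked pairs by Lemma \ref{lem:roots}(b). By Lemma \ref{lem:roots}(c), any two points of a degenerate line are linked to a common point. So $f$ is constant on $\Omega$, a contradiction. \qed

\section{Residual Transitivity for Random Forms}\label{sec:random}

Let $V_m$ be the space of forms over $\F_p$ of degree two in each of $m$ variables, with the uniform probability. A \emph{slice} is obtained by fixing the coordinates outside a set $S$ of directions. A \emph{regular component} of a slice is a class of zeros under regular moves in the directions of $S$. It depends only on the restriction of $F$ to the slice. We use the following facts.
\begin{enumerate}[(R1)]
\item Any three of the restrictions $F_t\in V_{m-1}$ to parallel slices $x_i=t$ are independent and uniform. Values of $F$ at two distinct points are independent.
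\item The group $\PGL_2(\F_p)^m$ preserves the law of $F$. So, for an invariant property of a zero, its probability at $z$ given $F(z)=0$ is the expected number of zeros having it, divided by $(p+1)^m/p$.
\item A nonzero form has $O(p^{m-1})$ zeros.
\item A sum of pairwise independent indicators has variance at most its mean. We combine this with Chebyshev's inequality.
\end{enumerate}
The goal of this section is the following statement.

\begin{proposition}\label{lem:transitive}
Let $n\geq86$. With probability $1-O(p^{-c})$, the set $X(\F_p)$ consists of smooth points and is a single regular component.
\end{proposition}

\subsection{Curves}
A smooth curve $E$ defined by a form in $V_2$ has genus one and contains no line. Let $L_1,L_2$ be the line bundles of degree two giving its projections. The involutions are $Q\mapsto L_2-Q$ and $Q\mapsto L_1-Q$, so $\tau=\sigma_1\sigma_2$ is the translation by $s=L_2-L_1\in\mathsf{Jac}(E)(\F_p)$. We call the curve \emph{good} if it is smooth and the order of $s$ is prime to $p$ and at least $p^{3/4}$.

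\begin{lemma}\label{lem:good}
A random form in $V_2$ is good with probability $1-O(p^{-c})$.
\end{lemma}
\begin{proof}
It is singular with probability $O(1/p)$. A smooth curve has a rational point, so it is isomorphic to its Jacobian. A given pair $(E,s)$ comes from $O(p^7)$ of the $p^9$ forms: there are at most four choices of $L_1$ up to translation, then $|\PGL_2(\F_p)|^2$ choices of projections, then a scalar. So it suffices to show that $O(p^{2-c})$ pairs $(E,s)$ are not good.

Fix a small $\eta>0$. There are $O(p)$ elliptic curves over $\F_p$, and $O(p^{1/2+\eta})$ of them have any prescribed number of points \cite[Prop.~1.9]{Len87}. This disposes of the curves whose order is divisible by $p$. Write $E(\F_p)\cong\Z/a\Z\times\Z/b\Z$ with $a\mid b$. Then $a\mid p-1$ by the Weil pairing, and $a^2$ divides $|E(\F_p)|$.

If $a\geq p^{1/12}$, then Hasse's bound and the divisor bound leave $O(p^{1/3+\eta})$ values of $|E(\F_p)|$, hence $O(p^{5/6+2\eta})$ curves. If $a<p^{1/12}$, there are at most $ad$ points of each order $d\mid b$, hence $O(p^{5/6+\eta})$ points of order less than $p^{3/4}$. In total we have $O(p^{11/6+2\eta})$ pairs.
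\end{proof}

\subsection{Surfaces}
\begin{lemma}\label{lem:surface}
For random $F\in V_3$, the expected number of pairs of zeros lying in different regular components is $O(p^{4-c})$.
\end{lemma}
\begin{proof}
A degenerate line exists with probability $O(1/p)$, and by (R3) this event contributes $O(p^3)$. Outside it all moves are regular. So it suffices to count the pairs not connected in $\G_1$, which we call \emph{separated}.

First consider pairs in a common slice, say $x_3=t_0$. Condition on $F_{t_0}$, assume that it is good, and let $O\neq O'$ be two of its orbits under $\langle\sigma_1,\sigma_2\rangle$. Each has at least $p^{3/4}$ points, and points $y\in O$, $y'\in O'$ differ in both coordinates.

For $t\neq t_0$, let $N_t$ count the pairs $(y,y')\in O\times O'$ lying in one orbit of $F_t$, with $N_t=0$ if $F_t$ is singular. A good curve has $\gg p^{7/4}$ pairs of points that lie in one orbit and differ in both coordinates. The group $\PGL_2(\F_p)^2$ is transitive on the $O(p^4)$ pairs in $(\PP^1)^2$ that differ in both coordinates. So each $(y,y')$ is counted with probability $\gg p^{-9/4}$, and $N_t$ has mean $\gg p^{-3/4}$. Also $N_t\leq64$: the curves at $t$ and $t_0$ either coincide, and then $N_t=0$, or meet in at most $8$ points. Hence $N_t>0$ with probability $\gg p^{-3/4}$, and in that case $O$ and $O'$ are connected. By (R1) and (R4), all $N_t$ vanish with probability $O(p^{-1/4})$. With Lemma \ref{lem:good}, the expected number of separated pairs lying in a common two dimensional slice is therefore $O(p^{3-c})$.

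Now let $t\neq t'$. For $b\in\PP^1(\F_p)$, the quadratics $F(\cdot,b,t)$ and $F(\cdot,b,t')$ both have a rational zero with probability at least $1/4$. These events are pairwise independent in $b$. So at least $p/5$ of them occur, except with probability $O(1/p)$. The exceptional pairs $(t,t')$ account for $O(p^3)$ pairs of zeros on average.

For the other $(t,t')$, zeros $z$ and $z'$ with third coordinates $t$ and $t'$ are joined by at least $p/5$ chains $z,u,u',z'$. Here $z,u$ lie in $x_3=t$, the points $u,u'$ lie in some $x_2=b$, and $u',z'$ lie in $x_3=t'$. If $z,z'$ are separated, so is a consecutive pair of each chain. When there is no degenerate line, a given pair occurs consecutively in $O(p^2)$ chains. We obtain the bound $O(p^{3-c}\cdot p^2/p)$.
\end{proof}

\subsection{Adding One Direction}
For $3\leq m\leq n$ put $\theta_m=1-m/4n$. A regular component of an $m$-dimensional slice is \emph{large} if it has at least $\theta_mp^{m-1}$ points. For $F\in V_m$, let $q_m$ be the probability that the regular component of $z$ is not large, given $F(z)=0$.

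We have $q_3=O(p^{-c})$. Indeed, by (R4) a form in $V_3$ has at least $(1-1/4n)p^2$ zeros, except with probability $O(p^{-2})$. Then each zero whose component is not large has $p^2/2n$ zeros outside that component. Now apply Lemma \ref{lem:surface} and (R2).

\begin{lemma}\label{lem:extension}
Let $3\leq m<n$ and $F\in V_{m+1}$. Condition on the restriction of $F$ to $x_{m+1}=t_0$, and let $W$ be a large component of that slice. Then, with probability $1-O(p^{-1-c})$, the set $W$ lies in a large component of $F$. Moreover $q_{m+1}=O(p^{-c})$.
\end{lemma}
\begin{proof}
The first assertion gives $q_{m+1}\leq q_m+O(p^{-1-c})$. So by induction we may assume that $q_m=O(p^{-c})$.

View $W$ as a subset of $(\PP^1)^m$. For $t\neq t_0$, call $t$ \emph{successful} if at least $|W|/4p$ points of $W$ lie in large components of $F_t$. By (R4), $F_t$ has at least $|W|/2p$ zeros in $W$, except with probability $O(p/|W|)=O(1/p)$. The expected number of these zeros outside large components is $q_m|W|/p$. By Markov's inequality, $t$ fails with probability $O(p^{-c})$. The failures are pairwise independent by (R1), so their number has mean and variance $O(p^{1-c})$. Thus at most $p/4n$ values fail, except with probability $O(p^{-1-c})$.

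The line in direction $m+1$ through a point of $W$ is degenerate with probability $p^{-2}$, and these events are pairwise independent. So fewer than $|W|/4p$ such lines are degenerate, except with probability $O(1/|W|)=O(p^{-2})$. Then, for each successful $t$, a regular move joins $W$ to a large component of $F_t$. The component of $W$ has at least $(1-1/4n)\theta_mp^m\geq\theta_{m+1}p^m$ points.
\end{proof}

\begin{lemma}\label{lem:giant}
With probability $1-O(p^{-c})$, all large components of all slices of $F\in V_n$ lie in one regular component of $X(\F_p)$.
\end{lemma}
\begin{proof}
Fix a slice with $m$ directions, $3\leq m<n$, and condition on the restriction of $F$ to it. By (R3) it has $O(1)$ large components. The $n-m$ slices obtained by freeing one more direction are independent, because in centered coordinates they involve disjoint sets of new monomials. By Lemma \ref{lem:extension}, a large component fails to lie in a large component of one of them with probability $O(p^{-(1+c)(n-m)})$. There are $O(p^{n-m})$ slices of this dimension.

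So, with probability $1-O(p^{-c})$, every large component can be extended step by step to a component with at least $\frac34p^{n-1}$ points. There is at most one such component, since $|X(\F_p)|<\frac32p^{n-1}$ with probability $1-O(1/p)$, by (R4).
\end{proof}

\subsection{Proof of Proposition \ref{lem:transitive}}
A given point is singular with probability $p^{-n-1}$. So all points of $X(\F_p)$ are smooth with probability $1-O(1/p)$. By Lemma \ref{lem:giant}, it remains to join each of them to a large component of some slice.

A \emph{tree of size $r$} is a sequence $z_0,\ldots,z_r$ in $(\PP^1)^n(\F_p)$ in which each $z_j$, $j\geq1$, differs from an earlier point in exactly one coordinate $i_j$, the indices $i_j$ being distinct. Put $S=\{i_1,\ldots,i_r\}$. The points agree outside $S$. The $i_j$-th coordinate of $z_j$ differs from the common $i_j$-th coordinate of the earlier points. Hence the evaluations at $z_0,\ldots,z_r$ are linearly independent on forms in the variables of $S$. There are $O(p^{n+r})$ trees of size $r$, so on average $O(p^{n-1})$ of them lie on $X$.

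Suppose that a tree of size $1\leq r\leq40$ lies on $X$. The probability that $\partial_iF$ vanishes at $z_0$ and $z_1$ for every $i\notin S$ is $p^{-2(n-r)}\leq p^{-n}$. So, with probability $1-O(1/p)$, this happens for no such tree. If $\partial_iF\neq0$ at a zero, the move in direction $i$ is regular and leads to a different point. Thus a smooth point starts a tree of size $1$ on $X$, and we can enlarge it by regular moves to a tree of size $41$.

Now fix a tree of size $41$ and condition on its lying on $X$. Choose $h=\lfloor(n-41)/3\rfloor$ disjoint triples of directions outside $S$. Consider the $42h$ three dimensional slices through the points of the tree in these triples of directions. By the independence of the evaluations, the restrictions of $F$ to them are independent, and each is uniform among the forms vanishing at the corresponding point. The probability that no point of the tree lies in a large component of its slices is therefore
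\[q_3^{42h}=O(p^{-6h})=O(p^{-2(n-43)})=O(p^{-n}).\]
With probability $1-O(1/p)$, this happens for no tree on $X$. \qed

\section{Holonomy Groups}\label{sec:holonomy}

\subsection{Transvections from Genus One Fibers}
Let $f\in V_2$ define a good curve $E$, and let $N$ be the order of $\tau$. The map $\tau^N$ acts on the family of all smooth curves in $V_2$, preserving each fiber and fixing $E$ pointwise. Its differential along $E$ is thus the identity plus a linear map
\[\Lambda\colon V_2\to H^0(E,T_E)\cong\F_p.\]
Here $\Lambda(g)$ is the vector field by which $\tau^N$ acts on the curve $f+\epsilon g=0$ over $\F_p[\epsilon]/(\epsilon^2)$.

\begin{lemma}\label{lem:shear}
The map $\Lambda$ is nonzero. For all but at most two $b\in\PP^1(\F_p)$, it is nonzero on the space of forms divisible by $(x_2-b)^2$.
\end{lemma}
\begin{proof}
Keep $E$ and $L_1$ constant, and take a nontrivial first order deformation of $L_2$. Its sections extend, since $H^1(E,L_2)=0$. So the embedding of $E$ deforms, and the image has an equation $f+\epsilon g=0$. On it $s$ has nonzero derivative, and so does $Ns$, since $p\nmid N$. Thus $\Lambda(g)\neq0$. As $p$ is odd, the spaces attached to any three values of $b$ span $V_2$.
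\end{proof}

\begin{proposition}\label{lem:irreducible}
With probability $1-O(p^{-c})$, there is a smooth point $P\in X(\F_p)$ such that $\Hol_P$ contains transvections generating an irreducible group.
\end{proposition}
\begin{proof}
By (R2), (R4) and Markov's inequality, it suffices to show that a given $P$ has this property with probability $1-O(p^{-c})$, given $F(P)=0$.

Center the coordinates at $P$. For $2\leq j\leq n$, let $E_j$ be the curve through $P$ in directions $1$ and $j$. By Lemmas \ref{lem:good} and \ref{lem:shear} and by (R2), the following hold with probability $1-O(p^{-c})$: we have $\partial_1F(P)\neq0$; each $E_j$ is good; and its map $\Lambda_j$ is nonzero on the span of $x_j^2,x_1x_j^2,x_1^2x_j^2$.

Let $v_2,\ldots,v_n$ be the basis of $T_P$ dual to $dx_2,\ldots,dx_n$. The vector $v_j$ is tangent to $E_j$, and we use it to identify vector fields on $E_j$ with scalars. Let $N_j$ be the order of $\sigma_1\sigma_j$ on $E_j$. Then $(\sigma_1\sigma_j)^{N_j}$ is a loop of regular moves at $P$. Its differential is $u\mapsto u+\ell_j(u)v_j$, where
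\[\ell_j(v_j)=0,\qquad\ell_j(v_k)=\Lambda_j(g_{jk})\quad(k\neq j),\]
and $g_{jk}$ is the restriction of $\partial_kF$ to the slice of $E_j$.

The coefficients of $x_1^\alpha x_j^2x_k$ in $F$, for $\alpha=0,1,2$, affect $g_{jk}$. They affect no other $g_{j'k'}$ and none of the curves $E_{j'}$. So, given all remaining coefficients, the off-diagonal entries of the matrix $(\ell_j(v_k))$ are independent and uniform. With probability $1-O(1/p)$ they are all nonzero and the matrix is invertible.

Let $W\neq0$ be a subspace invariant under these transvections. By invertibility some $\ell_j$ is nonzero on $W$, so $v_j\in W$. Since $\ell_k(v_j)\neq0$ for $k\neq j$, all $v_k$ lie in $W$.
\end{proof}

\begin{lemma}\label{lem:spread}
Let $\nu$ be a probability measure on $\F_p^d\setminus\{0\}$ invariant under an irreducible group generated by transvections. Then $\nu(W)\leq(\dim W)/p$ for every proper subspace $W$.
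\end{lemma}
\begin{proof}
If $W\neq0$, some generator $\gamma(u)=u+\lambda(u)w$ does not preserve $W$. Then $w\notin W$, and $W_0=W\cap\ker\lambda$ is smaller than $W$. The sets $\gamma^s(W\setminus W_0)$, $0\leq s<p$, are disjoint. Hence $\nu(W)\leq1/p+\nu(W_0)$, and we conclude by induction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We may assume the conclusions of Propositions \ref{lem:transitive} and \ref{lem:irreducible}. Then $\Omega=X(\F_p)$ is connected and consists of smooth points, and all its holonomy groups are conjugate. The dual of an irreducible group generated by transvections is again such a group. By Lemma \ref{lem:spread}, a hyperplane of $T_P^\ast$ contains at most a proportion $(n-2)/p<1/2$ of any orbit. So every degenerate line is spread.

Each of the $(p+1)^{n-1}$ lines in a given direction is degenerate with probability $p^{-3}$, and these events are pairwise independent. So a degenerate line exists with probability $1-O(1/p)$. Given that a line is degenerate, the linear parts of $A,B,C$ form a uniform $3\times(n-1)$ matrix. It has rank less than three with probability $O(p^{-(n-3)})$. The expected number of lines where this occurs is $O(p^{n-4}p^{-(n-3)})=O(1/p)$.

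Hence, with probability $1-O(p^{-c})$, degenerate lines exist, and all of them are spread and are flopping for every lift $F$. Theorem \ref{thm:criterion} and Proposition \ref{lem:graphs} finish the proof. \qed

\subsection{Proof of Theorem \ref{thm:k3}}
We use forms congruent modulo $p^2$ to
\begin{equation}\label{eqn:k3}
F=q(x)(y^2+z^2+p)+t(x)z(1-y)+r(x)y,
\end{equation}
where $q,t,r$ are integral binary quadratic forms. Put $T=t/q$ and $R=r/q$ modulo $p$. We first choose $q,t,r$ modulo $p$ so that they are linearly independent and, at every point of $\PP^1(\F_p)$:
\begin{enumerate}[(i)]
\item $q\neq0$, $T\neq\pm2$, and $T'\neq0$;
\item $(R,T)\neq(0,0)$, and $R^2+T^2R+T^2$ does not have a double zero.
\end{enumerate}

Since $\sum_s\left(\frac{4-s^2}{p}\right)=\pm1$, some $\nu=4-s^2$ is a nonsquare, and necessarily $s\neq0$. Let $\delta$ be a nonsquare, and parametrize the conic $T^2-\delta W^2=\nu$ by $(T,W)=(t/q,w/q)$. It has no rational point at infinity, none with $W=0$, and none with $T=\pm2$. The critical points of $T$ are those with $W=0$. This gives (i).

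There are $p^3$ choices for $r$. We discard the $p^2$ in the span of $q,t$, and the at most $2p^2$ that share a rational zero with $t$. At a double zero $x_0$ as in (ii), $R(x_0)$ is one of at most two roots of a quadratic polynomial. Its discriminant $T^2(T^2-4)$ is nonzero, as $T=0$ would force $R=0$. So the root is simple, and $R'(x_0)$ is determined by it. This discards at most $2p(p+1)$ further choices. As $5p^2+2p<p^3$ for $p\geq7$, a valid $r$ remains.

Let $L$ be the degenerate line $y=z=0$, and let $\Omega$ be its component. Because $q$ has no rational zero, the moves in $y$ and $z$ are regular and keep $y,z$ finite. The move in $x$ does not change $y,z$. So on $\Omega$ the equation reads
\[y^2+z^2-Tyz+Ry+Tz=0.\]
For fixed $x$ the left side has a single critical point, the center of the conic, with value $-(R^2+T^2R+T^2)/(4-T^2)$. A singular point of the surface would give a double zero of this function. By (ii), $\Omega$ consists of smooth points.

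The coefficients of \eqref{eqn:k3} in $x$ span the same $\Z_p$-module as $y^2+z^2+p$, $z(1-y)$ and $y$. So $L$ is the only degenerate line in $\Omega$, and it is flopping. Both facts depend only on $F$ modulo $p^2$.

It remains to check that $L$ is spread. Let $P=(x_0,0,0)$. On each plane of constant $x$, the map $\tau=\sigma_2\sigma_3$ is affine, fixes the center, and has linear part $\left(\begin{smallmatrix}T&-1\\1&0\end{smallmatrix}\right)^2$. Write $T=\lambda+\lambda^{-1}$ in an \'etale neighborhood of $x_0$. By (i), $\lambda(x_0)\neq\pm1$ and $\lambda'(x_0)\neq0$. In eigencoordinates based at the center,
\[\tau(x,u,v)=(x,\lambda^2u,\lambda^{-2}v).\]
The order $N$ of $\lambda(x_0)^2$ is prime to $p$, and $\tau^N$ fixes the plane $x=x_0$ pointwise. Normalizing $dx(e_P)=1$, we get
\[d\tau^N(e_P)=e_P+e',\qquad e'=2N\frac{\lambda'(x_0)}{\lambda(x_0)}\,(0,u(P),-v(P)).\]
By (ii) the point $P$ is not the center, so $e'\neq0$. As $d\tau^N$ fixes $e'$, the $\Hol_P$-orbit of the direction of $e_P$ has at least $p$ elements. So Theorem \ref{thm:criterion} applies.

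A congruence class of integral forms is Zariski dense, so it contains forms defining smooth surfaces over $\Q$. Finally, the set $Z$ of Section \ref{sec:flop} is empty when $n=3$. So each $\sigma_i$ is analytic, hence Lipschitz, on the compact manifold $M(\Omega)$. The expanders $\G_k'(\Omega)$ therefore have bounded degree. \qed

\section{Generalizations}\label{sec:general}

\subsection{Issues regarding Markoff Surfaces}
The Markoff equation is monic in each variable. No degenerate line meets its affine part, and $\Gamma$ acts isometrically on $X_D^\ast(\Z_p)$. Lemma \ref{lem:regular} still holds, but nothing replaces Proposition \ref{lem:flop}. So this paper does not prove that Markoff graphs are expanders, modulo $p$ or modulo $p^k$. There is a similar division over the reals, where the spectral gap for general groups of isometries is the open case \cite{DDZ26}.

\subsection{Issues regarding Uniformity}
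Our constant $\varepsilon$ depends on $F$ and $p$. The proof gains only on the tubes, which typically fill a proportion of about $n/p^2$ of $X(\Z_p)$. A bound uniform in $p$ would need a further idea. The bound $n\geq86$ is used only to connect every last point in Proposition \ref{lem:transitive}, whereas flopping lines are typical as soon as $n\geq5$.

\begin{question}
\begin{enumerate}
\item Does Theorem \ref{thm:main} hold for every $n\geq5$?
\item For a fixed general Wehler form over $\Z$ in at least five variables, does $\Gamma$ have a spectral gap on $X(\Z_p)$ for all large $p$? Can the gap be independent of $p$?
\end{enumerate}
\end{question}

\end{document}
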